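\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\W}{\mathsf W}
\newcommand{\M}{\mathsf M}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rel}{Rel}

\title{On the Chow ring of holomorphic symplectic varieties of Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a projective deformation of a generalized Kummer variety, we show that every cohomological relation among divisors and Chern classes holds in the Chow ring. This establishes the Beauville--Voisin conjecture for varieties of Kummer type in all dimensions.
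\end{abstract}

\maketitle

On a projective K3 surface, Beauville and Voisin \cite{BV} found that the second Chern class and all products of two divisors are proportional in the Chow group. The Beauville--Voisin conjecture \cite{Beauville}, \cite{Voisin} predicts more generally that on a projective irreducible holomorphic symplectic variety, the subring of the rational Chow ring generated by divisors and Chern classes injects into cohomology. We prove the conjecture for the whole series of generalized Kummer deformation types, in the following stronger form.

\begin{theorem}
Let $K$ be a projective holomorphic symplectic variety of generalized Kummer type, of dimension $2n\geq 4$. Let $\Gamma\simeq(\Z/(n+1))^4$ be the group of automorphisms of $K$ acting trivially on $H^2$ and $H^3$. There is a graded subalgebra of $CH^\star(K)_\Q^\Gamma$ which contains all divisors and all Chern classes of $K$, and which maps isomorphically onto the $\Gamma$-invariant algebraic classes in $H^\star(K,\Q)$. In particular, the Beauville--Voisin conjecture holds for $K$.
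\end{theorem}

\vskip.1in

The conjecture was proved by Fu \cite{Fu} for the generalized Kummer varieties of abelian surfaces; see also \cite{FV}. These lie in countably many hypersurfaces of the four-dimensional moduli spaces. For divisors alone, it is known in the presence of an isotropic divisor class \cite{Riess}, and in dimension six \cite{FF}.

Our starting point is the argument of Marian and Zhao \cite{MZ}. The diagonal of a moduli space is a Chern class of the extension complex, so cycles are controlled by integrals of the universal Chern character. A general $K$ does not come from a surface, and there is no Hilbert scheme on which to evaluate these integrals. We show instead that they are rigid. They satisfy two systems of polynomial identities, one from the diagonal and one from wall-crossing, and these force them to be the canonical lifts of their cohomology classes.

\vskip.2in

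We first recall the linear algebra of an abelian surface $A$; see \cite{Markman2}. Let $V=H^\star(A)$. For families of objects $\cE,\cF$ over a base $B$, let $\W(\cE,\cF)=\RHom(\cE,\cF)[1]$ be the relative extension complex on $B$. Riemann--Roch gives
\begin{equation}\label{RR}
\ch\W(\cE,\cF)=(\ch\cE^\vee,\ch\cF).
\end{equation}
Here $\vee$ multiplies $H^{2k}(B)$, $k\in\frac12\Z$, by $(-1)^{\lfloor k\rfloor}$, and $(\ ,\ )$ is a bilinear form on $V$ which is the Mukai pairing on $V^{\rm ev}$. The fourfold $J=A\times\widehat A$ acts on $D^b(A)$. Up to a twist by a class in $H^2(J)$, we have on $J\times B$
\begin{equation}\label{action}
\ch(j\cE)=e^{\gamma(\theta)}\ch\cE,\qquad \gamma(\theta)=\theta_1\gamma_1+\dots+\theta_8\gamma_8 .
\end{equation}
The $\theta_i$ are a basis of $H^1(J)$, and the $\gamma_i$ are the Clifford operators which make $V$ the spin representation of $\Spin(H_1(J))$. The equivariant maps
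$$\End V\to H^\star(J),\quad\Phi\mapsto\operatorname{str}(e^{-\gamma(\theta)}\Phi),\qquad\quad
\Omega:\Lambda^2V^{\rm ev}\to H^2(J),\quad x\wedge y\mapsto\tfrac12(x,\gamma(\theta)^2y)$$
are isomorphisms. So is $\gamma(\cdot)x:H_1(J)\to V^{\rm odd}$, for any $x\in V^{\rm ev}$ with $x^2\neq0$.

A general $K$ arises from a deformation of $D^b(A)$. This construction is due to Bayer, Perry, Pertusi and Zhao, and was announced in \cite{Pertusi}. We give at the end a proof of the form which we need.

\begin{lemma}\label{category}
Let $K$ be very general in a component of the moduli space of polarized varieties of Kummer type. There are an abelian surface $A$, orthogonal classes $v,w\in V^{\rm ev}$ of positive square, and a smooth proper deformation $\mathcal C$ of $D^b(A)$, with the following properties.
\begin{itemize}
\item[(1)] $\mathcal C$ is the equivariant category of a symplectic $\Z/2$-action on $D^b(X)$, where $X$ is a projective K3 surface. The action fixes a stability condition $\sigma\in\operatorname{Stab}^\dagger(X)$. The Serre functor of $\mathcal C$ is $[2]$, and the dual involution $\iota$ deforms $(-1_A)^\star$.
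\item[(2)] The Mukai vectors of objects form a lattice in $N=\Q v+\Q w$, in which $v$ and $w$ are primitive. The central charge identifies $N_{\mathbb R}$ with $\C$.
\item[(3)] For $x=v,w$, a moduli space of stable objects of class $x$ on $A$ deforms to a smooth projective component $\M_x$, of dimension $x^2+2$, of the moduli space of $\sigma$-stable objects of $\mathcal C$. The variety $K$ is the Albanese fibre of $\M_w$.
\item[(4)] $A\times\widehat A$ deforms to an abelian fourfold $J$ of autoequivalences of $\mathcal C$. For all objects, the natural map
$$\RHom(E_0,E_0)\otimes\RHom(E,F)\to\RHom_J\big(\RHom(jE_0,E),\RHom(jE_0,F)\big)$$
is an isomorphism.
\end{itemize}
\end{lemma}

Fix such data, and identify $H^\star(J)$ with $H^\star(A\times\widehat A)$ by parallel transport. We use complex coefficients from now on; the cycles entering the theorem will all be rational. Let $T=N^\perp\subset V^{\rm ev}$, a space of dimension six.

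The homological motives generated by $J$ are the representations of a reductive group $\mathbb G$. We claim that $\mathbb G=\mathbb G_m\cdot\Spin(T)$. The subgroup acting trivially on the Tate motive fixes the point class, and it fixes the quadratic form on $H_1(J)$, which is the class of the line bundle $L$ in the proof of Lemma \ref{chern} below. It therefore lies in $SO(8)$. It also fixes $\ch\W(jE,F)$ for $E,F$ in $\M_v$ or $\M_w$, hence lies in $\Spin(T)$. Conversely, $T$ is the primitive second cohomology of $K$ and is very general, so the Hodge group of $J$ is already $\Spin(T)$.

O'Sullivan \cite{OS} proved that the symmetrically distinguished cycles on an abelian variety form a subalgebra of the Chow ring which maps isomorphically onto the algebraic cohomology. These cycles, which we call {\it distinguished}, include the symmetric divisors, and are preserved by pullback and pushforward along homomorphisms. They define a tensor functor $\rho\mapsto h(\rho)$ from representations of $\mathbb G$ to Chow motives. For $B$ smooth and projective, set
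$$R(B)=\bigoplus_{\rho\ \rm irreducible}\Hom(h(\rho),h(B))\otimes\rho .$$
This is a graded-commutative algebra with an action of $\mathbb G$, the degree being half the weight. It has pullbacks, pushforwards and a cycle class map to $H^\star(B)$, and
$$CH^\star(J^r\times B)=\big(H^\star(J^r)\otimes R(B)\big)^{\Spin(T)} .$$
Write $R({\rm pt})=\C\oplus\mathfrak m$, where $\mathfrak m$ is the ideal of homologically trivial elements. It contains no nonzero $\Spin(T)$-invariants. A cycle on $J^r$ is distinguished exactly when its coefficients lie in $\C$.

We note a form of Nakayama's lemma: {\it a finitely generated $\mathbb G$-stable ideal $\mathfrak a\subset R({\rm pt})$ with $\mathfrak a=\mathfrak m\mathfrak a$ is zero.} Indeed, let $U$ be a finite-dimensional representation generating $\mathfrak a$. By reductivity its inclusion factors through an equivariant map $U\to\mathfrak m\otimes U$. This is a homologically trivial endomorphism of $h(U)$, hence is nilpotent by Kimura's theorem \cite{Kimura}. Thus $U=0$.

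\begin{lemma}\label{chern}
Every family $\cE$ of objects of $\mathcal C$ over a smooth connected projective $B$ has a Chern character $\ch\cE\in(V\otimes R(B))^{\Spin(T)}$, additive and compatible with pullbacks and twists. It satisfies \eqref{RR} and \eqref{action}, and $\iota$ changes the sign of its odd part. Its components $\ch_k$ vanish for $k<0$, and $\ch_0$ is the Mukai vector.
\end{lemma}

\begin{proof}
After an isogeny, the elements of $J$ form a family of autoequivalences, with
$$j\circ j'=(j+j')\otimes L(j,j'),\qquad\iota\circ j\circ\iota=(-j)\otimes L'(j)$$
for line bundles $L,L'$. Twisting the family by a $\Q$-line bundle on $J$, we arrange that \eqref{action} holds exactly in cohomology and that $L'$ is torsion. The bundle $L$ is trivial on both axes, so its class is symmetric and distinguished.

Let $\Phi(\cE,\cF)\in\End V\otimes R(B)$ correspond to the cycle $\ch\W(j\cE,\cF)$ on $J\times B$. Applying $j$ to $\cF$, applying $\iota$ to both families, or exchanging them by Serre duality transforms the graded pieces of this cycle by distinguished correspondences. These operations are therefore given by the same linear maps as in cohomology on $A$, where $\Phi(\cE,\cF)=\ch\cF\otimes(\ch\cE^\vee,\cdot\,)$. The same is true of the convolution over $J$ in Lemma \ref{category}(4). Taking $E_0=E\oplus\iota E$ with $E\in\M_w$, and $e_0=2w$, we obtain
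$$\Phi(E_0,\cF)\,\Phi(\cE,E_0)=e_0^2\,\Phi(\cE,\cF).$$
Hence $P=\Phi(E_0,E_0)/e_0^2$ is an idempotent. Modulo $\mathfrak m$ it is the orthogonal projector $P_0$ onto $e_0$. Since $\mathfrak m$ has no invariants, $P_0PP_0=P_0$. Then $P-PP_0P$ is an idempotent with entries in $\mathfrak m$, and vanishes by Nakayama's lemma. We may thus insert $P_0$ between the two factors on the left above. Setting
$$\ch\cF=\Phi(E_0,\cF)\,e_0/e_0^2,$$
we find $\Phi(\cE,\cF)=\ch\cF\otimes(\ch\cE^\vee,\cdot\,)$. At $j=0$ this gives \eqref{RR}. The statements on $j$ and $\iota$ follow from those for $\Phi$.

Finally, $T$ occurs in $H^2(J)$ and $V^{\rm odd}\simeq H^1(J)$. The corresponding parts of $\ch_k$ thus lie in $CH^{k+1}(h^2(J)\otimes h(B))$ and $CH^{k+1/2}(h^1(J)\otimes h(B))$. The first group vanishes for $k<0$ and is $NS(J)_\C$ for $k=0$, and the second vanishes for $k<0$. So $\ch_0$ is a constant element of $N$. It is the Mukai vector, since both compute the Euler pairings with $\iota$-invariant objects of classes $2v$ and $2w$.
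\end{proof}

For $0\neq x\in N$, consider a formal series $\ch=x+\ch_{1/2}+\ch_1+\cdots$, with $\ch_k$ valued in $V^{\rm ev}$ for $k$ integral and in $V^{\rm odd}$ otherwise. It has a unique factorization
$$\ch=e^{h}\,e^{\gamma(\theta)}\,\ch^\natural,\qquad\ch^\natural_{1/2}=0,\quad(x,\ch_1^\natural)=0,$$
with $h$ of degree $1$ and $\theta_1,\dots,\theta_8$ of degree $\frac12$. A {\it descendent} of class $x$ is a polynomial with complex coefficients in $\theta$ and the coordinates of $\ch^\natural$; that is, a polynomial in $\ch$ invariant under twisting. It is {\it reduced} if it does not involve $\theta$. Evaluated on a twisted universal family, descendents give elements of $R(\M_x)$.

The argument of \cite{MZ}, based on Markman's calculation \cite[Lemma 4]{Markman1}, uses only stability and Serre duality. It gives
\begin{equation}\label{diag}
c_{m-1}(\W)=0,\qquad c_m(\W)=\Delta\quad\text{on}\ \ \M_x\times\M_x,\qquad m=x^2+2 .
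\end{equation}
By \eqref{RR}, descendents therefore span $H^\star(\M_x)$. Moreover $\M_x$ is the whole moduli space, as in \cite{KLS}: for a stable object $F$ of class $x$, the degree of $c_m\W(\cdot\,,F)$ on $\M_x$ is independent of $F$, and would vanish for $F\notin\M_x$.

The connected group $J$ acts on $\M_x$. By \eqref{action} it translates $\theta$ and fixes $\ch^\natural$. Hence for $D$ reduced and $f$ any polynomial,
$$\int_{\M_x}D\,f(\theta)=\langle D\rangle_x\int_Jf,\qquad\text{with}\quad\langle D\rangle_x\in R({\rm pt}).$$
The action of $\iota$ shows that $\langle D\rangle_x=0$ when $D$ is odd. The main point of the paper is:

\begin{proposition}
For every reduced descendent $D$, we have $\langle D\rangle_w\in\C$.
\end{proposition}

\noindent Let us deduce the theorem. The action map $K\times J\to\M_w$ is a Galois cover whose group acts on $K$ through $\Gamma$, since this is so on $A$ \cite{Yoshioka1}, \cite{Markman2}. The class $\theta$ is constant on $K$, because $b_1(K)=0$. Thus $\int_KD$ is a fixed nonzero multiple of $\langle D\rangle_w$. Through the embedding $V\simeq V\otimes e_0\subset H^\star(J)$, each $\ch^\natural_k$ is a cycle on $J\times K$. A product of $r$ such cycles, pulled back from different factors, is a $\Gamma$-invariant correspondence $\xi$ from $J^r$ to $K$. We have:
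\begin{itemize}
\item[(a)] for any two such correspondences, ${}^t\xi'\circ\xi$ is distinguished;
\item[(b)] the projector averaging over $\Gamma$ is a sum of terms $\xi\circ d\circ{}^t\xi'$ with $d$ distinguished;
\item[(c)] the Chern classes of $K$ lie in the span $\mathcal D(K)$ of the cycles $\xi_\star d$ with $d$ distinguished.
\end{itemize}
Indeed (a) is the proposition. For (b), pull \eqref{diag} back to $K\times K\times J$ by $(E,F,j)\mapsto(E,jF)$, and integrate over $J$. For (c), use that $\W|_\Delta$ is the tangent bundle up to trivial summands. In both cases \eqref{RR} yields a $\Spin(T)$-invariant polynomial in $\ch^\natural$, and invariant tensors are distinguished cycles.

An arbitrary projective variety of Kummer type is a specialization of very general ones along a curve. After a finite base change, $J$, $\xi$ and the relations above are defined at the generic point of the curve. The fourfold $J$ has good reduction by the N\'eron--Ogg--Shafarevich criterion, since $\ch^\natural_{3/2}$ identifies $H^1(J)$ with $H^3(K)$. The group $\Gamma$ is locally constant in families. Distinguished cycles specialize to distinguished cycles, since they are defined by asking that certain cohomological relations hold modulo rational equivalence. So (a), (b) and (c) hold for every $K$.

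Now $\mathcal D(K)$ is a graded subalgebra of $CH^\star(K)^\Gamma$. By (b), any invariant cycle can be written
$$z=\sum\xi_\star\,d_\star\,{}^t\xi'_\star z .$$
If $z\in\mathcal D(K)$ is homologically trivial, then each ${}^t\xi'_\star z$ is distinguished by (a) and homologically trivial, so $z=0$. For general $z$, replacing ${}^t\xi'_\star z$ by the distinguished cycle with the same class gives an element of $\mathcal D(K)$ homologous to $z$. When $z$ is a divisor, this element equals $z$. The theorem follows.

\vskip.2in

We turn to the proposition. The first system of identities is \eqref{diag}. It provides finitely many reduced descendents $e_a,e^a$ such that
\begin{equation}\label{gluing}
\langle D_1D_2\rangle_x=\sum_a\langle D_1e_a\rangle_x\,\langle e^aD_2\rangle_x .
\end{equation}

The second system comes from extensions $F\to G\to E$, with $F\in\M_v$ and $E\in\M_w$. Choose the sign of $v$ so that the phases satisfy $\phi(v)<\phi(w)<\phi(v)+1$, and put $u=v+w$. We use the letters $F,E,G$ also for formal Chern characters of classes $v,w,u$. Write $c_z(\W)=\sum_ic_i(\W)z^{\operatorname{rk}\W-i}$, computed by \eqref{RR}. For a polynomial $Y(F,E)$ invariant under simultaneous twisting, define
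\begin{align*}
[\,Y\,]&=\int_{\M_v\times\M_w}\Res_z\ \frac{Y(e^zF,E)}{c_z\W(E,F)},\\
(\Pi Y)(G)&=\int_{\M_v}\Res_z\ Y(e^{-z}F,\,G-e^{-z}F)\ c_z\W(F,G),
\end{align*}
where $\Res_z$ is the coefficient of $z^{-1}$. Thus $\Pi Y$ is a descendent of class $u$ with coefficients in $R({\rm pt})$. We regard descendents of class $u$ as polynomials in $(F,E)$ by setting $G=F+E$. The operator $\Pi$ is linear over them and lowers the degree by one.

\begin{lemma}\label{reciprocity}
For $Y,Y'$ even, we have $[\,Y\cdot\Pi Y'\,]=[\,Y'\cdot\Pi Y\,]$.
\end{lemma}

We postpone the proof. To use the lemma we keep track of Hodge types, which are defined on every representation of $\mathbb G$. We have
$$V^{\rm ev}=\C e\oplus V_0\oplus\C\bar e,\qquad V_0=N\oplus T^{1,1}.$$
For $k$ integral the coordinates of $\ch_k$ have types $(k-1,k+1)$, $(k,k)$, $(k+1,k-1)$ accordingly. Otherwise they have types $(k\pm\frac12,k\mp\frac12)$. Let $\bar\omega$ and $\omega$ be the coefficients of $e$ and $\bar e$ in $\ch_1^\natural$, of types $(0,2)$ and $(2,0)$. We repeatedly use the following observation.
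\begin{itemize}
\item[$(\ast)$] Descendents have types $(p,q)$ with $p,q\geq0$. A reduced descendent with $q=0$ is a polynomial in $\omega$, and one with $p=0$ is a polynomial in $\bar\omega$.
\end{itemize}
Put $n_x=x^2/2-1$, so that $n_u=n_v+n_w+1$. A superscript $0$ will denote reduction modulo $\mathfrak m$, that is, the cohomological value. For $x=v,w$, the functional $\langle\ \rangle^0_x$ vanishes outside type $(2n_x,2n_x)$. Let $\Rel_x$ be the kernel of the pairing $\langle D_1D_2\rangle^0_x$ on reduced descendents. Since $\M_x$ has trivial canonical bundle and descendents span its cohomology, $(\ast)$ gives $\langle\omega^{n_x}\bar\omega^{n_x}\rangle_x^0\neq0$.

The odd variables of $F$, $E$ and $G=F+E$ are related by
$$\gamma(\theta^G)u=\gamma(\theta^F)v+\gamma(\theta^E)w .$$
We use $\theta^G$ and $\vartheta=\theta^F-\theta^E$ as coordinates, and view polynomials in $\vartheta$ as forms on $J$. Put $\mathsf a=\theta^G_1\cdots\theta^G_8$, and write $\equiv$ for equality modulo $\theta^G$. Then
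$$\omega_G\equiv\omega_F+\omega_E+\omega_J,\qquad\bar\omega_G\equiv\bar\omega_F+\bar\omega_E+\bar\omega_J,$$
for forms $\omega_J,\bar\omega_J$ in $\vartheta$ of types $(2,0)$ and $(0,2)$. These are nondegenerate. Indeed $\Omega(e\wedge x)$ is a nondegenerate $(2,0)$-form whenever $x\in V_0$ and $x^2\neq0$. The locus $\theta^G=0$ is the orthogonal complement of the diagonal for the symplectic form $\Omega(e\wedge v)\oplus\Omega(e\wedge w)$, and the diagonal carries the nondegenerate form $\Omega(e\wedge u)$. In particular, multiplication by $\omega_J\bar\omega_J$ is injective on $H^{1,1}(J)$.

The complex $\W(E,F)$ has rank zero. The part of its first Chern class involving $\vartheta$ is the nonzero $(1,1)$-form $\Theta=\Omega(w\wedge v)$. Let $\alpha$ be a form in $\vartheta$ of type $(p,q)$ with $p$ odd, and let $Y$ be a polynomial in $\omega_J,\bar\omega_J$ and reduced descendents of $F$ and $E$. The residue then contributes $-c_1\W(E,F)$, and by parity only $\Theta$ survives integration over $J$. So for a constant $c\neq0$,
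\begin{equation}\label{easy}
[\,\mathsf a\,\alpha\,Y\,]=c\,\big(\langle\ \rangle_v\otimes\langle\ \rangle_w\big)\int_J\Theta\,\alpha\,Y .
\end{equation}

\begin{lemma}\label{nonzero}
There is a form $\beta_0$ of type $(1,3)$ such that $Y_0=\beta_0\,\bar\omega_F^{\,n_v}\bar\omega_E^{\,n_w}$ satisfies $\Pi^0Y_0\equiv\bar\omega_G^{\,n_u}$.
\end{lemma}

\begin{proof}
For any $\beta_0$ the result has type $(0,2n_u)$, so modulo $\theta^G$ it is a multiple of $\bar\omega_G^{\,n_u}$. To find the multiple we take $G=u+te$. Then $\vartheta$ is an invertible linear function of $\theta^F$. By $(\ast)$, integration against $\bar\omega_F^{\,n_v}$ amounts to setting $F^\natural=v+t'\bar e$ and extracting the coefficient of $t'^{\,n_v}$. As $\beta_0\bar\omega_J=0$, the factor $\bar\omega_E^{\,n_w}$ becomes $t^{n_w}$. We must show that the coefficient of $t'^{\,n_v}$ in $c_{v^2+1}\W(F,G)$ has a nonzero part of type $(3,1)$ in $\theta^F$.

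Modulo forms with $q\geq2$ we have
$$\ch\W(F,G)=\big(v-t'\bar e,\ e^{-\gamma(\theta^F)}(v+te)\big)+\Omega(v\wedge w).$$
Write the first term as $\ch\W'$. Then $c_{v^2+1}(\W)=c_{v^2+1}(\W')+\Omega(v\wedge w)\,c_{v^2}(\W')$. In the last factor we can discard all forms with $q\geq1$, which leaves
$$\ch\W'=v^2+t\,\big(\Omega(v\wedge e)-t'(e,\bar e)\big).$$
The second summand therefore contributes a nonzero multiple of $t^{n_v+1}\Omega(v\wedge w)\,\Omega(v\wedge e)\neq0$. The first summand cannot cancel it. For there is an element of $\Spin(V_0)$ fixing $v$ and sending $w$ to $-w$, and it preserves the first summand while changing the sign of the second.
\end{proof}

\begin{proof}[Proof of the proposition]
Let $\mathfrak a\subset\mathfrak m$ be the ideal generated by all differences $\langle D\rangle_x-\langle D\rangle^0_x$, for $x=v,w$. It is $\mathbb G$-stable. It is finitely generated, since only finitely many $\ch^\natural_k$ are nonzero on $\M_x$, and \eqref{gluing} expresses every integral through those with a bounded number of factors.

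Suppose $\mathfrak a\neq0$. By Nakayama's lemma $\mathfrak a/\mathfrak m\mathfrak a\neq0$. This space has even weight, so it is a representation of $SO(T)$, and it has no invariants. Every nonzero dominant weight of $SO(6)$ dominates $(1,0,0)$ or $(1,1,0)$. Thus the weight $(0,1,0)$ or $(0,1,1)$ occurs, where the first coordinate corresponds to the Hodge decomposition and the other two to a maximal torus $\mathbb T\subset\Spin(T^{1,1})$. Projecting to a weight line gives a homomorphism
$$\C\oplus\mathfrak a/\mathfrak m\mathfrak a\to\C[\epsilon]/\epsilon^2,$$
where $\epsilon$ has Hodge type $(s,s)$ for some $s\in\Z$, and has {\it nonzero} $\mathbb T$-weight. We obtain functionals
$$\langle\ \rangle^\epsilon_x=\langle\ \rangle_x^0+\epsilon\,\delta_x,\qquad(\delta_v,\delta_w)\neq(0,0),$$
which satisfy \eqref{gluing} and Lemma \ref{reciprocity}. We show in three steps that $\delta_v=\delta_w=0$.

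\vskip.07in

{\it Step 1.} We first determine $\delta_x(\omega^nD)$, where $n=n_x$ and $D$ is a monomial. It vanishes unless $D$ has type $(s,2n+s)$ and nonzero $\mathbb T$-weight. In that case $D=gD'$, where $g$ is a coordinate along $V_0$ or $V^{\rm odd}$. The type $(p,q)$ of $g$ satisfies $1\leq p\leq s$ and $q\leq p+1$. In particular $s\geq1$ and $\omega^ng\in\Rel_x$. By \eqref{gluing}, $\delta_x$ vanishes on $\Rel_x\cdot\Rel_x$, so we may assume $D'\notin\Rel_x$.

The type of $D'$ is $(s-p,2n+s-q)$, which forces $q\geq s$. If $p=s-1$, then $D'$ has type $(1,2n)$. It lies in $\Rel_x$, as by $(\ast)$ there is nothing of type $(2n-1,0)$ to pair it with. Hence $p=s$. By $(\ast)$ again, $D'=\bar\omega^n$ and $g$ is a coordinate of $\ch_s^\natural$ along $V_0$.

The values $\delta_x(\omega^n\bar\omega^ng)/\langle\omega^n\bar\omega^n\rangle^0_x$ are the coordinates of a vector $\lambda_x\in V_0$. It lies in $T^{1,1}$, because $\mathbb T$ acts trivially on $N$. Placing $\epsilon\lambda_x$ in degree $s$, we have shown that
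\begin{equation}\label{block}
\langle\omega^nD\rangle^\epsilon_x=\langle\omega^n\bar\omega^n\rangle_x^0\cdot\big(\text{coefficient of $t^n$ in }D(x+te+\epsilon\lambda_x)\big)
\end{equation}
for all reduced $D$, with $\lambda_x=0$ if $s\leq0$. The same formula holds for $\bar\omega$ and $\bar e$, with the same $\lambda_x$.

\vskip.07in

{\it Step 2.} We show that $\lambda_v=\lambda_w=0$. We may assume $s\geq1$. Let $\alpha$ be a form of type $(3,1)$ and nonzero $\mathbb T$-weight, and apply Lemma \ref{reciprocity} to
$$Y=\mathsf a\,\alpha\,\omega_F^{n_v}\omega_E^{n_w},\qquad Y'=Y_0\cdot g,\qquad g=(v,\ch_sG^\natural).$$
The descendent $\Pi^\epsilon(\alpha\,\omega_F^{n_v}\omega_E^{n_w})$ has type $(2n_u,0)$. By $(\ast)$ it has no $\epsilon$-term, and modulo $\theta^G$ it is a multiple of $\omega_G^{n_u}$. Its $\mathbb T$-weight is nonzero, so $\Pi^\epsilon Y=0$. Likewise $\Pi^\epsilon Y_0$ has no $\epsilon$-term. By Lemma \ref{nonzero} we get
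$$[\,Y\,\bar\omega_G^{\,n_u}\,g\,]^\epsilon=0 .$$
We evaluate this using \eqref{block} for both $F$ and $E$. The factor $\Res_z\,g/c_z\W(E,F)$ has type $(s+1,s+1)$. Its term without $\epsilon$ is killed by $\alpha$, and the coefficient of $\epsilon$ is a $(1,1)$-form $\Xi$ in $\vartheta$. The equation becomes
$$\int_J\alpha\,\bar\omega_J\,\Xi=0 .$$
The form $\Xi$ has nonzero $\mathbb T$-weight and $\alpha$ was arbitrary of nonzero weight. Hence $\bar\omega_J\Xi=0$, and $\Xi=0$.

It remains to compute $\Xi$. The classes $g$ and $\ch_k\W(E,F)$ for $k\leq s$ have no $\epsilon$-term, as its coefficient would be a constant of nonzero $\mathbb T$-weight. As a polynomial in $z$, the class $g$ has leading term $v^2(w^2/u^2)^sz^s/s!$. So $\Xi$ is a nonzero multiple of the coefficient of $\epsilon$ in $\ch_{s+1}\W(E,F)$, which is
$$\Omega\big(w\wedge\lambda_v+(-1)^s\lambda_w\wedge v\big).$$
Since $\Omega$ is injective and $\lambda_v,\lambda_w\in T$, both vectors vanish. We conclude that
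\begin{equation}\label{exact}
\delta_x(\omega^{n_x}D)=\delta_x(\bar\omega^{n_x}D)=0\qquad\text{for all $D$, and $x=v,w$.}
\end{equation}

\vskip.07in

{\it Step 3.} We show by descending induction on $i$ that $\delta_w(\omega^iD)=0$ for all $D\in\Rel_w$. For $i=n_w$ this is \eqref{exact}. Assume it for some $i\geq1$. As the cohomological pairing is perfect modulo $\Rel_w$, there is then a reduced descendent $S=\omega^i+\epsilon S'$ with $\langle S\,\cdot\,\rangle^\epsilon_w=\langle\omega^i\,\cdot\,\rangle_w^0$. Choose forms $\alpha,\beta$ of types $(1,1)$ and $(1,3)$ with
$$\int_J\Theta\,\alpha\,\omega_J\bar\omega_J\neq0,\qquad\int_J\Theta\,\beta\,\omega_J\neq0 .$$
For an even $D\in\Rel_w$, set
$$Y=\mathsf a\,\alpha\,\omega_F^{n_v}\,S(E),\qquad Y'=\beta\,\bar\omega_F^{\,n_v}\,D(E).$$
Let $Y^0$ be $Y$ at $\epsilon=0$. By $(\ast)$, $\Pi^0Y^0=\kappa\,\mathsf a\,\omega_G^{n_v+i}$ for a constant $\kappa$. This constant is nonzero. Indeed Lemmas \ref{reciprocity} and \ref{nonzero} give
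$$[\,Y_0\,\omega_G^{n_w+1-i}\cdot\Pi^0Y^0\,]^0=[\,Y^0\,\omega_G^{n_w+1-i}\,\bar\omega_G^{\,n_u}\,]^0,$$
and by \eqref{easy} the right side is a nonzero multiple of $\int_J\Theta\,\alpha\,\omega_J\bar\omega_J$.

Now apply Lemma \ref{reciprocity} to $Y$ and $Y'$. On the left side, each integral over $\M_v$ contains $\omega^{n_v}$ or $\bar\omega^{n_v}$, and the integral over $\M_w$ contains $S$. By \eqref{exact} and the choice of $S$,
$$[\,Y\cdot\Pi^\epsilon Y'\,]^\epsilon=[\,Y^0\cdot\Pi^0Y'\,]^0=[\,Y'\cdot\Pi^0Y^0\,]^0=0,$$
the last equality because $D\in\Rel_w$. On the right side, the $\epsilon$-term of $\Pi^\epsilon Y$ contributes nothing for the same reason. Therefore
$$\kappa\,[\,\mathsf a\,\beta\,\bar\omega_F^{\,n_v}\,\omega_G^{n_v+i}\,D(E)\,]^\epsilon=0 .$$
By \eqref{easy} and \eqref{exact}, only the term $\omega_F^{n_v}\omega_J\,\omega_E^{i-1}$ of $\omega_G^{n_v+i}$ contributes. We obtain $\langle\omega^{i-1}D\rangle_w^\epsilon=0$, which completes the induction.

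For $i=0$ we find that $\delta_w$ vanishes on $\Rel_w$. Thus $\langle\,\cdot\,\rangle_w^\epsilon=\langle(1+\epsilon U)\,\cdot\,\rangle^0_w$ for some descendent $U$. Substituting in \eqref{gluing} gives $\delta_w=2\delta_w$, so $\delta_w=0$. Exchanging $v$ and $w$, and changing the sign of one of them, gives $\delta_v=0$. This contradiction shows that $\mathfrak a=0$.
\end{proof}

\vskip.2in

Two geometric statements remain to be proved.

\begin{proof}[Proof of Lemma \ref{reciprocity}]
Let $B$ be a smooth projective generically finite cover of $\M_v\times\M_v\times J^r$ which carries untwisted universal objects $F,F'$ for the first two factors. All spaces are taken over $B$, and $\chi$ denotes pushforward to $K_0(B)$. Let $Z$ be the derived projectivization of $\RHom(E,F[1])$ over $\M_w$. It parametrizes nonsplit extensions $F\to G\to E$. Let $Z'\to Z$ be the derived projectivization of $\RHom(F',G)$. Both complexes have amplitude $[0,1]$, since $\Hom(E,F)=\Hom(G,F')=0$. By the projective bundle formula, $[\,Y\cdot\Pi Y'\,]$ is the virtual integral of $Y(F,G-F)\,Y'(F',G-F')$ over $Z'$, where $F'$ is twisted so as to map to $G$. We must show that such integrals are symmetric in $F$ and $F'$.

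This would be clear if all the extensions were stable, for $Z'$ would be a fibre square over the moduli space of class $u$. In general we cross walls. For a perfect complex $\mathcal H$ of rank $\ell$, put
$$S_k(\mathcal H)=\operatorname{Sym}^k\mathcal H^\vee-(-1)^\ell\operatorname{Sym}^{-k-\ell}\mathcal H\otimes\det\mathcal H .$$
When $\mathcal H$ has amplitude $[0,1]$, this is the pushforward of $\mathcal O(k)$ from its projectivization. The derived determinant on $X$ \cite{STV} defines a function $\mathsf c$ of degree $-1$ on the derived stack of objects of $\mathcal C$, whose differential at $G$ is the trace $\Ext^2(G,G)\to\C$. On any stack carrying an object $G$, the superscript ${\rm red}$ will denote the derived zero locus of $\mathsf c(G)$. Let $\mathfrak M_y$ be the stack of semistable objects of class $y$. It has a proper good moduli space \cite{BO}. We claim that for a perfect complex $P$ of weight $k$ on the stack of objects $G$,
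\begin{equation}\label{wall}
\chi(Z,P)=\chi\big(\mathfrak M_u^{\rm red},\ P\otimes S_k\RHom(F,G)\big).
\end{equation}
Granting this, for $P$ of weight $k+k'$ we have
$$\chi\big(Z',P\otimes\mathcal O(k')\big)=\chi\big(\mathfrak M_u^{\rm red},\ P\otimes S_k\RHom(F,G)\otimes S_{k'}\RHom(F',G)\big),$$
which is symmetric. The virtual tangent class of $Z'$ is $\W(G,G)-\W(F,G)-\W(F',G)$, which is also symmetric. Let $P$ run through products of Adams operations of these three complexes and of the $\W(j_iE_0,G)$, $1\leq i\leq r$. Linear combinations of their Chern characters give all products of the graded pieces. Riemann--Roch therefore yields the symmetry of all the integrals in question, and the lemma.

To prove \eqref{wall}, let $\phi(u)\leq\psi<\phi(w)$, and let $\mathcal P$ be the slicing of $\sigma$. Consider the derived stack $\mathfrak X_\psi$ of triangles $F\to G\to E$, with $F$ the given object, $G$ of class $u$, and
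$$G\in\mathcal P(\psi-1,\psi],\qquad E\in\mathcal P[\psi,\psi+1).$$
The phases of $G$ lie in $[\phi(v),\psi]$, so $\mathfrak X_\psi$ is of finite type. Its tangent complex is $\RHom(E,G)[1]$. A nonzero map $G\to F$ would split the triangle and force $\psi=\phi(w)$. Thus $\Ext^2(F,G)=0$, which gives $\Ext^{\geq3}(E,G)=0$, and $\mathfrak X_\psi$ is quasi-smooth. On the obstruction space $\Ext^2(E,G)$, the differential of $\mathsf c(G)$ is Serre dual to the map $G\to E$. This map is nonzero because $F$ is indecomposable. So $\mathfrak X_\psi^{\rm red}$ is quasi-smooth as well.

Let $Q_\psi^+$ and $Q_\psi^-$ be the open loci where $E$, respectively $G$, has no Harder--Narasimhan factor of phase $\psi$. They parametrize the subobjects $E\subset F[1]$ in a heart of $\sigma$. They are thus fixed loci in Quot spaces on $X$, and are proper by \cite[Section 11]{BLMNPS}. They change at only finitely many values of $\psi$. For $\psi$ close to $\phi(w)$ they equal $Z$. The reduced structure then has the same virtual tangent class as $Z$, hence the same virtual class \cite{Siebert}.

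Each of $Q^\pm_\psi$ is the open stratum of a $\Theta$-stratification of $\mathfrak X_\psi$, indexed by the class $y$ of the factor $C$ of phase $\psi$ in $E$, respectively in $G$. The centre of a stratum is $Q'\times\mathfrak M_y$, where $Q'$ is the analogous Quot space of triangles $F\to G'\to E'$, and $G=G'\oplus C$. We apply the virtual non-abelian localization theorem \cite{HL} to $\mathfrak X^{\rm red}_\psi$. For a quasi-smooth stack with a $\Theta$-stratification, whose open stratum and centres $\mathfrak Z$ have proper good moduli spaces, it states that $\chi(P)$ is the sum of $\chi(P)$ on the open stratum and the terms $\chi(\mathfrak Z,P/e(N_{\mathfrak Z}))$. Each such term is the Euler characteristic of a perfect complex on $\mathfrak Z$.

If $G'$ and $E'$ are nonzero, then $G'\to E'$ is nonzero, and $\mathsf c(G)$ and $\mathsf c(C)$ have everywhere independent differentials on the centre. Multiplication by $\mathsf c(C)$ is then an exact differential on the homotopy sheaves of the structure sheaf of the reduced centre. The virtual structure sheaf vanishes, and the stratum contributes zero. Now $E'\neq0$ since $\psi<\phi(w)$, and $G'=0$ occurs only for $\psi=\phi(u)$. Hence $\chi(Z,P)=\chi(Q^{+,{\rm red}}_{\phi(u)},P)$.

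Finally, $\mathfrak X_{\phi(u)}$ is the total space of $\mathcal H=\RHom(F,G)$ over $\mathfrak M_u$, and the stratum with $G'=0$ is the zero section. The whole stack gives the first term of $S_k(\mathcal H)$. Subtracting the contribution of the zero section gives the second. This proves \eqref{wall}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{category}]
Varieties birational to generalized Kummer varieties are dense in each component of the moduli space \cite{MP}. By \cite{Yoshioka2}, such a polarized variety is the Albanese fibre of a moduli space of $\sigma_0$-stable objects of primitive class $w$ on an abelian surface $A$, with polarization induced by $\sigma_0$. Let $v\in w^\perp$ be the primitive class corresponding to the polarization. Without crossing a wall for $w$, we can move $\sigma_0$ until its central charge lies in $N_\C$. A strictly semistable object of class $v$ would have a stable factor whose class has nonnegative square, bounded projection to $N$, and nonzero projection to $T$. This happens only on finitely many Noether--Lefschetz divisors, which we avoid.

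Let $p:D^b(A)\to D^b({\rm Km}\,A)$ be induction for $-1_A$ followed by the McKay equivalence. By \cite{Elagin}, $D^b(A)$ is the equivariant category of the dual involution $\tau$ of $D^b({\rm Km}\,A)$, with forgetful functor $p$. In cohomology, $p$ identifies $V^{\rm ev}$ with the $\tau$-invariants and doubles the form. It preserves primitivity, since its adjoint is surjective on integral classes. The stability condition $\sigma_0$ induces a $\tau$-invariant one in the distinguished component \cite{MMS}, which we also call $\sigma_0$.

The lattice $\Lambda=p(T)^\perp$ is algebraic, of signature $(2,16)$, and its discriminant group has at most six generators. It therefore contains a hyperbolic plane. We may replace ${\rm Km}\,A$ by a derived equivalent K3 surface $X_0$ for which this plane is $H^0\oplus H^4$, by an equivalence respecting the distinguished components \cite{Hartmann}. No algebraic $(-2)$-class is orthogonal to $\Lambda$, since the central charge lies in $\Lambda_\C$. So we may assume that $\Lambda$ contains an ample class. After a deck transformation of Bridgeland's covering \cite{Bridgeland}, we may also assume that $\sigma_0$ is joined to the large volume limit by a path with central charges in $\Lambda_\C$.

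Let $\mathcal X\to S$ be a four-dimensional algebraic family through $X_0$, versal for keeping $\Lambda$ algebraic. We freely replace $S$ by an \'etale neighbourhood of $0$. The kernel of $\tau$ is rigid, and it is semiregular because $HH^2(X_0)$ acts faithfully on cohomology. Its Chern character remains of Hodge type. It therefore deforms uniquely over $S$ \cite{Pridham}, and by rigidity so does the $\Z/2$-action. The equivariant categories form a smooth proper family with Serre functor $[2]$. By \cite[Theorems 22.2 and 24.1]{BLMNPS}, large volume stability conditions exist over $S$ and can be deformed along the above path. Thus $\sigma_0$ extends to a stability condition $\sigma$ over $S$.

On a very general fibre $X$, the involution $\tau$ fixes $\sigma$. Indeed a semistable object at the geometric generic point specializes to a $\sigma_0$-semistable object, so its image under $\tau$ is semistable of the same phase by openness. The invariant algebraic classes on $X$ span $p(N)$. This proves (1) and (2).

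The obstruction to deforming a stable equivariant object of class $v$ or $w$ lies in its one-dimensional invariant $\Ext^2$. The trace maps it injectively to the obstruction for the determinant, which vanishes since $\Lambda$ stays algebraic. So the two relative moduli spaces are smooth over $S$ near $0$. Each central fibre has an ample class of the form $\pm\det\W(\cdot\,,F)$, with $F$ in the other moduli space \cite{Yoshioka2}, and this class extends. We obtain smooth projective families. The universal object identifies the primitive period of the Albanese fibre of $\M_w$ with the period of $X$. By the local Torelli theorem these Albanese fibres dominate the given component, which proves (3).

The autoequivalences of our family of categories form a group algebraic space, locally of finite type over $S$ \cite{TV}. Its Lie algebras $HH^1\simeq HH_1$ have constant dimension, since Hochschild homology is locally free in smooth proper families \cite{Mathew}. The identity component is therefore smooth over $S$. Its central fibre is $A\times\widehat A$, so it is an abelian scheme near $0$. On $A$, the map in (4) is an isomorphism because it is induced by Orlov's equivalence $D^b(A\times A)\simeq D^b(A\times\widehat A)$ \cite{Orlov}. It suffices to test the map on a generator, so it remains an isomorphism near $0$.
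\end{proof}

This completes the proof of the theorem. \qed

\vskip.3in

\begin{remark}
The diagonal formula is due to Markman \cite{Markman1}. After \cite{MZ}, it was applied to the motives of moduli spaces by B\"ulles \cite{Bulles}. The spin representation and the fourfold $J$ are central to Markman's work \cite{Markman2} on varieties of Kummer type. The algebra $R({\rm pt})$ underlies O'Sullivan's proof of his theorem, and the use of distinguished cycles to split the Chow ring was proposed by Fu and Vial \cite{FV}. The residues defining $[\ ]$ and $\Pi$ are of the kind appearing in Joyce's wall-crossing formulas \cite{Joyce}. The comparison of reduced Quot schemes with projective bundles, in which a second cosection kills the intermediate walls, follows Oberdieck \cite{Oberdieck}. For wall-crossing by non-abelian localization, see also \cite{KM}.
\end{remark}

\begin{remark}
Properties (a) and (b) identify the invariant motive $h(K)^\Gamma$, as an algebra, with O'Sullivan's lift of the ring $H^\star(K)^\Gamma$. The cohomological grading therefore lifts to a multiplicative Chow--K\"unneth decomposition of $h(K)^\Gamma$, with all Chern classes in the part of grade zero. This is the multiplicative splitting sought by Beauville \cite{Beauville}, for the $\Gamma$-invariant cycles on any variety of Kummer type. The rest of the motive is not generated by descendents, and our argument says nothing about it.
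\end{remark}

\begin{remark}
The conjecture for general varieties of $K3^{[n]}$ type is not addressed here; see \cite{MSY} for a proposed approach to the splitting. Our proof uses the fourfold $J$ twice. Finite-dimensionality of its motive reduces the problem to first order, and the forms $\alpha$ and $\beta$ on $J$ lower the power of $\omega$ in Step 3.
\end{remark}

\end{document}
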